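\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\bS}{\mathbf S}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cR}{\check R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sa}{\mathsf a}
\renewcommand{\sb}{\mathsf b}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf On the superdiffusion of spin in the isotropic Heisenberg chain}

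\vspace{5mm}
{\bf MSC}: 82B23, 82C10, 82C70

\vspace{6mm}
{\bf Abstract}

\vspace{3mm}
\parbox{13cm}{\small We prove that spin transport in the isotropic spin-$1/2$ Heisenberg chain at infinite temperature has dynamical exponent $3/2$. The second moment of the spin--spin correlation function grows as $t^{4/3}$, and the variance of the magnetisation carried across a bond grows as $t^{2/3}$. Both statements are two-sided, hold at all large times, and are exact up to powers of $\ln t$. The main step shows that certain correlation functions built from fused $R$-matrices satisfy the linear integral equations of Bethe strings, with remainders that can be bounded. No assumption on Bethe roots or on hydrodynamics is used.}
\end{center}

\section*{Introduction}

The Heisenberg chain is the isotropic member, $\Delta=1$, of the XXZ family of spin-$1/2$ chains. On the lattice $\Z$, its time evolution $O\mapsto O(t)$ is generated by
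\[
H=J\sum_{x\in\Z}\big\{\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}+\sigma^3_x\sigma^3_{x+1}\big\}.
\]
The constant $J$ only fixes the unit of time. We take $J=1/2$, so that $H$ is, up to a constant, the sum of the transpositions $P_{x,x+1}$. The infinite temperature state is the normalised trace $\tau$.

The spin $S_x=\sigma^3_x/2$ obeys the conservation law $\dot S_x=\mathfrak j_{x-1}-\mathfrak j_x$, with $\mathfrak j_x=i[P_{x,x+1},S_{x+1}]$. Its transport is described by
\[
\mathcal C(x,t)=\tau\big[S_x(t)S_0\big],\qquad \mathcal J_x(t)=\int_0^t\mathfrak j_x(s)\,\dd s,\qquad \Gamma_t(x)=\tau\big[\mathcal J_x(t)\mathcal J_0(t)\big].
\]
These are tied together by the non-negative function
\begin{equation}\label{Sigma}
\Sigma(k,t)=\sum_x\Gamma_t(x)\cos kx=\sum_x\mathcal C(x,t)\,\frac{1-\cos kx}{1-\cos k},\qquad \Sigma(0,t)=\sum_xx^2\,\mathcal C(x,t).
\end{equation}
Diffusion would mean $\Sigma(0,t)\asymp t$, and ballistic transport $\Sigma(0,t)\asymp t^2$.

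Most of what is believed about this model comes from the Bethe Ansatz, through the assumption that Bethe roots condense on densities which solve linear integral equations. For the real roots that describe the ground state and its particle-hole excitations, condensation was proved by Kozlowski \cite{Ko}, see also \cite{DKKMT}. Non-zero temperatures lie outside these results, because the relevant roots are then complex. They are expected to form strings of all lengths, whose densities solve an infinite system of integral equations \cite{Ta} and evolve according to generalised hydrodynamics \cite{BCDF,CDY}.

A prominent prediction in this area is that spin in the Heisenberg chain is neither diffusive nor ballistic. Simulations by \v Znidari\v c \cite{Zn} and by Ljubotina, \v Znidari\v c and Prosen \cite{LZP} indicated that it spreads over distances $t^{2/3}$, as in the Kardar--Parisi--Zhang class. Ilievski, De Nardis, Medenjak and Prosen \cite{IDMP} argued from the string densities that the diffusion constant diverges. Gopalakrishnan and Vasseur \cite{GV} then explained the exponent by a kinetic argument, in which strings of length $t^{1/3}$ dominate. The exponent has since been measured in several experiments \cite{Sch,Wei,Ros}.

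Much less has been proved. Prosen \cite{Pr} bounded the diffusion constant from below by means of a quadratically extensive charge, and this method was developed in \cite{MKP,Do}. For stochastic models such as the exclusion process, the exponent is a theorem \cite{BS}, but its proof uses monotone couplings that are not available for a quantum chain. To our knowledge, no unconditional power-law bound separating the Heisenberg chain from diffusive or from ballistic behaviour was known.

The present paper establishes the predicted exponent. Statements at non-zero wave number are given in Theorems \ref{upper} and \ref{lower}.

\begin{theorem*}
There are constants $c,C>0$ such that, for all $t\ge2$,
\[
c\,\frac{t^{4/3}}{(\ln t)^{8/3}}\le\sum_xx^2\,\mathcal C(x,t)\le C\,t^{4/3}(\ln t)^{4/3},
\qquad
c\,\frac{t^{2/3}}{(\ln t)^{16/3}}\le\tau\big[\mathcal J_0(t)^2\big]\le C\,t^{2/3}(\ln t)^{2/3}.
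\]
Moreover, $\limsup_{t\to\infty}t^{-4/3}\sum_xx^2\,\mathcal C(x,t)>0$.
\end{theorem*}

The proof does not locate any Bethe root. We extend the height function of the magnetisation to a lattice that has one direction for each spin and each rapidity. Its covariance is harmonic in the rapidity, up to a term bounded by a static quantity. On the edge of a strip it satisfies an exact fusion relation. These two facts produce the integral equations of the strings, with a remainder. Solving them with a cut-off $M$ on the string length gives, in essence,
\[
\partial_t\Sigma\le C\big(M\ln^2t+\sqrt\Sigma/M\big)\qquad\text{for every }M .
\]
This is a rigorous form of the kinetic argument of \cite{GV}, and it yields the upper bound. The lower bound comes from a sum rule for the current and one auxiliary spin of size about $t^{1/3}$.

Several ingredients have known antecedents. Moving lines by the Yang--Baxter equation is Baxter's $Z$-invariance \cite{Ba}. The fusion relation is that of Kirillov and Reshetikhin \cite{KR}, and its conversion into integral equations follows the pattern of Kl\"umper and Pearce \cite{KP}. Higher-spin transfer matrices were shown to generate quasi-local charges in \cite{IMP} and were linked to string densities in \cite{IQDB}. Currents were represented by differentiating auxiliary lines in \cite{Po}.

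Section \ref{S1} constructs the height function and relates it to the dynamics. Section \ref{S2} contains the static estimates. Section \ref{S3} derives the integral equations and the upper bound, and Section \ref{S4} proves the lower bound. Appendix \ref{A} establishes a spectral gap used in Section \ref{S2}. Throughout, $c$ and $C$ are absolute constants that may change from line to line, and $\tau$ is the normalised trace on whichever space is under discussion.

\section{Some properties of a height function built from fused $R$-matrices}\label{S1}

\subsection{Lines and braidings}

Let $V_D$ be the irreducible unitary representation of $SU(2)$ of dimension $D=2s+1$, with generators $\bS=(S^1,S^2,S^3)$. On $V_D\otimes V_{D'}$, put $\bQ=\bS_1+\bS_2$ and let $\Pi_j$ project on total spin $j$. A \emph{vector operator} is a triple $X$ with $[Q^a,X^b]=i\epsilon_{abd}X^d$. By the Wigner--Eckart theorem \cite{Ed}, it changes $j$ by at most one, and each block $\Pi_jX\Pi_{j'}$ is determined up to a scalar. One has
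\begin{equation}\label{WE}
\sum_a\operatorname{Tr}\big[\Pi_jS_1^a\,\Pi_{j-1}S_1^a\big]=\frac{\big((s+s'+1)^2-j^2\big)\big(j^2-(s-s')^2\big)}{4j}.
\end{equation}

The rational $R$-matrix on $V_D\otimes V_{D'}$ is
\begin{equation}\label{R}
R(u)=\sum_j\rho_j(u)\Pi_j,\qquad \rho_{s+s'}=1,\qquad\frac{\rho_{j-1}(u)}{\rho_j(u)}=\frac{u-ij}{u+ij}.
\end{equation}
These matrices satisfy the Yang--Baxter equation for any three spins \cite{KRS}. They are regular and invertible for $|\Im u|<1$. When $D'=2$,
\begin{equation}\label{Lax}
R(u)=\frac{u+i/2+i\,\bS\cdot\boldsymbol\sigma}{u+iD/2}.
\end{equation}

A \emph{line} is a pair $\sa=(D,z)$, whose \emph{rapidity} $z$ satisfies $|\Im z|<1/2$. It carries the space $V_\sa=V_D$, and its conjugate is $\bar\sa=(D,\bar z)$. The \emph{braiding} of two lines is
\[
\cR_{\sa\sb}=P\,R(z_\sa-z_\sb):V_\sa\otimes V_\sb\to V_\sb\otimes V_\sa,
\]
where $P$ is the flip. It intertwines the actions of $SU(2)$, and \eqref{R} gives
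\begin{equation}\label{braid}
\cR_{\sb\sa}\cR_{\sa\sb}=1,\qquad\cR_{\sa\sa}=1,\qquad\cR_{\sa\sb}^{\,\dagger}=\cR_{\bar\sa\bar\sb}^{-1},\qquad\cR_{\sa\bar\sa}>0 .
\end{equation}
For the last property, note that if $\Im z=\al$, the eigenvalues of $\cR_{\sa\bar\sa}$ on spins $j$ and $j-1$ have ratio $(j+2\al)/(j-2\al)$.

\subsection{The height function}

A \emph{word} is a finite integer combination of \emph{letters} $[\sa]=[D,z]$, with the convention $[1,z]=0$. Words form an abelian group. A word is \emph{real} if it is fixed by conjugation, and \emph{positive} if its coefficients are non-negative. A \emph{spin word} contains only letters $[2,v]$ with $v\in\R$. We put $e=[2,0]$.

Consider a finite family of labelled lines. Each ordering of the family defines a tensor product. By the Yang--Baxter equation and \eqref{braid}, the braidings identify all these tensor products consistently.

For a subset $I$ of the family, let $[I]$ be the sum of its letters. Let $\Phi_I$ be the sum of the operators $S^3$ of the lines of $I$, taken in any ordering that lists $I$ first. Two such orderings differ by braidings inside $I$ and inside its complement. These commute with the sum, so $\Phi_I$ is well defined.

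\begin{lemma}\label{height}
There is an even function $\V$ on words such that, in every family,
\[
\tau[(\Phi_I-\Phi_J)^2]=\V([I]-[J]).
\]
It is jointly holomorphic in the rapidities of the letters. For any words $g_i$ and complex numbers $c_i$ with $\sum c_i=0$, one has $-\sum_{i,l}\bar c_ic_l\,\V(\bar g_i-g_l)\ge0$.
\end{lemma}

\begin{proof}
Put $p=[I\setminus J]$ and $q=[J\setminus I]$, and use the ordering $(I\cap J,\,I\setminus J,\,J\setminus I,\text{ rest})$. Then $\Phi_I-\Phi_J$ acts on the two middle groups only, and
\begin{equation}\label{V}
\tau\big[(\Phi_I-\Phi_J)^2\big]=\tau\big[(S_p-\cR_{pq}^{-1}S_q\cR_{pq})^2\big].
\end{equation}
Here $\cR_{pq}$ exchanges the two groups, and $S_p,S_q$ are their total spins. The right side depends only on $p$ and $q$, and is holomorphic. Since $\cR_{\sa\sa}=1$, the operator $\Phi_I$ does not change when a line of $I$ is traded for an identical line outside $I$. Letters common to $p$ and $q$ can therefore be cancelled, so \eqref{V} depends only on $p-q$.

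For the last claim, add a real word to all the $g_i$ so as to make them positive. Write $g_i=[I_i]$ in a family made of real lines and conjugate pairs. Work in an ordering where the two lines of each pair are adjacent, and let $\mathbf B>0$ be the product of the braidings inside the pairs. By the third relation in \eqref{braid}, $\Phi_I^\dagger$ is the matrix of $\Phi_{\bar I}$ in the conjugate ordering. Thus $\Phi_I^\dagger=\mathbf B\Phi_{\bar I}\mathbf B^{-1}$. With $X=\sum c_i\mathbf B^{1/2}\Phi_{I_i}\mathbf B^{-1/2}$, the sum in the statement equals $2\tau[X^\dagger X]$.
\end{proof}

Let $\mathcal H$ be the Hilbert space generated by the formal sums $\sum c_i\Phi(g_i)$, $\sum c_i=0$, with
\[
\Big\langle\sum c_i\Phi(g_i),\sum c'_l\Phi(h_l)\Big\rangle=-\frac12\sum\bar c_ic_l'\,\V(\bar g_i-h_l).
\]
For positive words, this is the trace of the product of the corresponding operators in any family that contains them, the first factor having its letters and coefficients conjugated. Real words $g$ act on $\mathcal H$ by the commuting unitaries $U_g:\Phi(h)\mapsto\Phi(h+g)$. Vectors of $\mathcal H$ depend holomorphically on their rapidities, because their Gram kernel is sesqui-holomorphic.

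\subsection{The link with the Heisenberg dynamics}

A \emph{test function} is a finitely supported $\phi:\Z\to\R$ with $\sum\phi(x)=0$ and $\sum\phi(x)^2\le1$. Given such a function, set $A(g)=\sum_x\phi(x)\Phi(xe+g)$, $A=A(0)$, and
\begin{equation}\label{K}
K(g)=\langle A,A(g)\rangle=-\frac12\sum_{x,y}\phi(x)\phi(y)\,\V\big(g+(x-y)e\big).
\end{equation}
The function $K$ is even, and $\langle A(g),A(h)\rangle=K(h-\bar g)$. For real $g$, the value $K(g)$ is real and $\|A(g)-A\|^2=2K(0)-2K(g)$.

Two test functions will be used to select a wave number $k$. Let $\phi_0$ be $\cos kx$ or $\sin kx$ restricted to $0\le x<L$, and put $\phi(x)=(2L)^{-1/2}\big(\phi_0(x)-\phi_0(x-2L)\big)$. Summing over the two choices, one has for any kernel $f$
\begin{equation}\label{select}
\sum_{\cos,\,\sin}\;\sum_{x,y}\phi(x)\phi(y)f(x-y)=\sum_xf(x)\cos kx+O\Big(\frac1L\sum_x|x|\,|f(x)|\Big).
\end{equation}

By the spectral theorem, the closed span of the vectors $U_gA$ can be identified with a space $L^2(\nu)$, where $\nu$ is a finite measure. Then $A$ is the constant $1$, and each $U_g$ is a function of modulus one. Define a real function $\omega\in L^2(\nu)$ by $i\omega=\partial_vA([2,v]-e)|_{v=0}$.

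\begin{lemma}\label{dyn}
One has $\int(\omega^2+\omega^4)\,\dd\nu\le C$ and
\[
q_\phi(t):=\int|e^{it\omega}-1|^2\,\dd\nu=\sum_{x,y}\phi(x)\phi(y)\,\Gamma_t(x-y).
\]
\end{lemma}

\begin{proof}
Put $g=\sum_{l=1}^n([2,v_l]-e)$. Since $U_g$ is the product of the functions $U_{[2,v_l]-e}$, the derivative $\partial_{v_1}\cdots\partial_{v_n}A(g)$ at $v=0$ is $(i\omega)^n$.

To compute $K(g)$, take $m$ lines $(2,0)$ followed by the lines $(2,v_1),\dots,(2,v_n)$. Choose $m$ large, and translate $\phi$ so that its support is far from $0$ and from $m$. In this ordering, $A$ is the operator $O=\sum_y\big(\sum_{x\ge y}\phi(x)\big)S_y$. In the ordering that lists the $n$ extra lines first, $A(g)$ is given by the same formula.

Moving the $l$-th extra line across the $m$ lines $(2,0)$ amounts to applying the gates $(1+iv_lP_{y,y+1})/(1+iv_l)$ in sequence. These equal $1$ at $v_l=0$, so each $\partial_{v_l}$ produces a commutator with $-iH$. Hence $\int\omega^n\dd\nu=\tau[O(-\mathrm{ad}_H)^nO]$.

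These moments are at most $C_\phi^n\,n!$, so they determine the measure. Thus $q_\phi(t)=\tau[(O(t)-O)^2]$. The conservation law gives $O(t)-O=-\sum\phi(x)\mathcal J_x(t)$, which proves the formula. Finally, $\mathrm{ad}_HO$ and $\mathrm{ad}_H^2O$ are sums, with coefficients $\phi(x)$, of translates of fixed traceless local operators. This bounds the two moments.
\end{proof}

\subsection{Conjugate pairs and fusion}

For $D\ge2$ and $z=\la+i\al$, we use from now on the notation
\[
p=[D,z]+[D,\bar z],\qquad\xi=\la^2+D^2,\qquad w=\tfrac12-|\al| .
\]
Let $B=\cR_{\sa\bar\sa}$ with $\sa=(D,z)$. The passage of the pair across a line $(2,0)$ is described by
\[
\sL=B^{1/2}R_{1\sigma}(z)R_{2\sigma}(\bar z)B^{-1/2}\quad\text{on }V_D\otimes V_D\otimes\mathbb C^2 .
\]
This operator is unitary, by the Yang--Baxter equation and \eqref{braid}. Multiply out \eqref{Lax} and use $\bS_1\times\bS_2=-\frac i2[\bQ^2,\bS_1]$. The result is
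\begin{equation}\label{L}
\mathfrak n\,\sL=\ell+i\la+i\,\boldsymbol\sigma\cdot\big(\bY+\tfrac i2\bQ\big),\qquad\bY=\la\bQ+\bZ,
\end{equation}
where $\mathfrak n=(z+iD/2)(\bar z+iD/2)$ satisfies $|\mathfrak n|\asymp\xi$, and
\begin{equation}\label{Zdef}
\ell=\la^2+\al^2+\frac{D^2-2}4-\frac{\bQ^2}2,\qquad
\bZ=i\sum_{j=1}^{D-1}\sqrt{j^2-4\al^2}\,\big(\Pi_j\bS_1\Pi_{j-1}-\Pi_{j-1}\bS_1\Pi_j\big).
\end{equation}
The operators $\ell$ and $\bY$ are Hermitian. These formulae extend $\sL$ continuously to $|\al|=1/2$.

\begin{lemma}\label{fusion}
Let $h$ be a spin word. The function $(\la,\al)\mapsto\V(h+p)$ is bounded, even in $\al$, and smooth up to $|\al|=1/2$. At $|\al|=1/2$ it equals
\begin{equation}\label{Tsys}
\big(1-D^{-2}\big)\,\V\big(h+[D+1,\la]+[D-1,\la]\big)+D^{-2}\,\V(h).
\end{equation}
If $h$ has at most $2\Lambda$ letters and $D\le\Lambda$, its second derivatives are at most $C\Lambda^4w^{-3/2}$.
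\end{lemma}

\begin{proof}
In \eqref{V}, the pair crosses only real lines of dimension $2$. The matrices \eqref{Lax} and their inverses are regular for $|\al|\le1/2$, which gives smoothness. Evenness follows from the symmetry of $p$.

Conjugation by $B^{1/2}$ leaves the total spins unchanged. It turns $\cR_{pq}$ into a product of unitaries, of which at most $2\Lambda$ depend on $(\la,\al)$. Each of these is $\sL$ with a shifted $\la$. By \eqref{L} and \eqref{Zdef}, the derivatives of $\sL$ of order $m=1,2$ have norm at most $Cw^{1/2-m}$. The total spins have norm at most $C\Lambda$. Both bounds follow.

At $|\al|=1/2$, the term $j=1$ of $\bZ$ vanishes. So $\sL$ splits into a scalar on $j=0$ and a block on $j\ge1$. Now multiply out $R_{1\sigma}(\la)R_{2\sigma}(\la)$ on $V_{D+1}\otimes V_{D-1}$, where $j$ runs over $1,\dots,D-1$. Up to a scalar, one gets \eqref{L} with the same $\ell$, and with $\bZ$ replaced by $\bZ'=-\bS_1\times\bS_2$.

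By \eqref{WE}, the blocks between $j-1$ and $j$ of $\bZ$ and of $\bZ'$ have the same squared norm $j(D^2-j^2)(j^2-1)/4$. Neither operator has diagonal blocks. They are therefore conjugate by an $SU(2)$-equivariant unitary that does not depend on $\la$. Splitting the trace in \eqref{V} over the two blocks, of dimensions $D^2-1$ and $1$, gives \eqref{Tsys}.
\end{proof}

\section{Static estimates}\label{S2}

Let $\mathsf v_x=U_e^x\mathsf v_0$ be translates of a vector of $\mathcal H$. For any test function, Young's inequality gives
\[
\Big\|\sum\phi(x)\mathsf v_x\Big\|^2\le\sum_x|\langle\mathsf v_0,\mathsf v_x\rangle|.
\]
Also $|\langle\mathsf v_0,\mathsf v_x\rangle|\le\|\mathsf v_0\|^2$. Hence
\begin{equation}\label{logtrick}
\|\mathsf v_0\|^2\le m,\quad|\langle\mathsf v_0,\mathsf v_x\rangle|\le m'e^{-c|x|/\xi}\quad\Longrightarrow\quad\Big\|\sum\phi(x)\mathsf v_x\Big\|^2\le C\,m\,\xi\ln\Big(2+\frac{m'}m\Big).
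\end{equation}

\subsection{Single lines}

Put $\mathsf t^\sa_x=\Phi(xe+[\sa])-\Phi(xe)$ and $\kappa_{\sa\sb}=\langle\mathsf t_0^{\bar\sb},\mathsf t_0^\sa\rangle=\kappa_{\sb\sa}$.

\begin{lemma}\label{single}
Let $\sb=(D,z)$ with $D\ge2$, and let $x\ge0$. Then
\begin{equation}\label{two}
\langle\mathsf t_0^{\bar\sb},\mathsf t_x^\sa\rangle=\kappa_{\sa\sb}\,r_\sb^{\,x},\qquad r_\sb=1-\frac1{z^2+D^2/4},\qquad\kappa_{(2,v),\sb}=\frac{D^2-1}{12\big((z-v)^2+D^2/4\big)} .
\end{equation}
For every test function, every real $\la$ and every $D\ge2$,
\begin{equation}\label{S12}
\|A([D,\la])-A\|^2\le CD^2\xi,\qquad\|A([D+1,\la])-A([D-1,\la])\|^2\le C\xi\ln^2D .
\end{equation}
The vector $A([2,v])-A$ and its first two derivatives have norm at most $C$ for $|v|\le1/8$.
\end{lemma}

\begin{proof}
Write $e^x$ for $x$ lines $(2,0)$. In the ordering $(\sb,e^x,\sa)$, the operator $\mathsf t_0^\sb$ is the spin of $\sb$. In the ordering $(e^x,\sb,\sa)$, the operator $\mathsf t_x^\sa$ acts on the last two lines only. So each line $(2,0)$ can be traced out once $\sb$ has crossed it. By \eqref{Lax}, and since $\sum_aS^aS^3S^a=(s(s+1)-1)S^3$,
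\[
\tau_\sigma\big[R(z)S^3R(z)^{-1}\big]=r_\sb S^3 .
\]
This gives the first formula. Since $R$ conserves the total spin, the same identity gives $\tau[R(z)S^3R(z)^{-1}\sigma^3/2]=(1-r_\sb)\,\tau[(S^3)^2]$. Here $\tau[(S^3)^2]=(D^2-1)/12$, and replacing $z$ by $z-v$ yields the formula for $\kappa$.

The first bound in \eqref{S12} follows by summing over $x$, as $\kappa_{\sb\sb}=(D^2-1)/12$. The same sum shows $\|A([2,v])-A\|\le C$ for complex $|v|\le1/4$. Cauchy's estimates then give the last claim.

For $D=2$, the second bound in \eqref{S12} is a case of the first. For $D\ge3$, put $\mathsf v_x=\mathsf t_x^{(D+1,\la)}-\mathsf t_x^{(D-1,\la)}$. On $V_{D+1}\otimes V_{D-1}$ one has $R(0)=\pm(-1)^j$, and the off-diagonal blocks of $\bS_1$ and $\bS_2$ are opposite. Therefore $\mathsf v_0=S_1^3-R(0)^{-1}S_2^3R(0)$ is the block-diagonal part of $S_1^3-S_2^3$. Since $(\bS_1-\bS_2)\cdot\bQ=D$, this part is $D\,Q^3/(j(j+1))$. Thus
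\[
\|\mathsf v_0\|^2=\frac{D^2}{3(D^2-1)}\sum_{j=1}^{D-1}\frac{2j+1}{j(j+1)}\le C\ln D .
\]
By \eqref{two}, $|\langle\mathsf v_0,\mathsf v_x\rangle|\le CD^2e^{-c|x|/\xi}$. Now apply \eqref{logtrick}.
\end{proof}

\subsection{The derivative in a complex rapidity}

Define $A'_z=\partial_\zeta A([D,\zeta]-[D,z])|_{\zeta=z}$.

\begin{prop}\label{energy}
For every test function, $\|A'_z\|^2\le C\,\xi\,(\ln D+w^{-2})\ln(2/w)$.
\end{prop}

\begin{proof}
One has $A'_z=\sum\phi(x)\mathsf y_x$, with $\mathsf y_x=\partial_\zeta\Phi(xe+[D,\zeta]-[D,z])|_{\zeta=z}$.

On $V_D\otimes V_D$, write $\cR(u)=PR(u)$, $\fh(u)=\cR(u)^{-1}\cR'(u)$ and $\fh=\fh(0)$. By \eqref{R}, $\fh(u)$ is a function of $j$ which is even in $u$. Its increment from $j-1$ to $j$ is $-2ij/(j^2+u^2)$. Differentiating the Yang--Baxter equation gives
\[
\fh_{23}(u)+\cR_{23}(u)\,\fh_{12}\,\cR_{23}(u)^{-1}=\cR_{12}(u)^{-1}\,\fh_{23}\,\cR_{12}(u)+\fh_{12}(u).
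\]
A partial trace of an $SU(2)$-invariant two-site operator is a scalar. Hence, for either sign,
\begin{equation}\label{Suth}
\begin{aligned}
\tau_1\big[\cR_{12}(u)^{\pm1}\fh_{23}\cR_{12}(u)^{\mp1}\big]&=\fh_{23}(u)+\text{const},\\
\tau_3\big[\cR_{23}(u)^{\pm1}\fh_{12}\cR_{23}(u)^{\mp1}\big]&=\fh_{12}(u)+\text{const}.
\end{aligned}
\end{equation}

Suppose lines $(D,z)$ and $(D,\zeta)$ stand at positions $l$ and $l+1$. In the set of the first $l$ lines, trade the former for the latter. This changes $\Phi$ by $(\zeta-z)[\fh_{l,l+1},S^3_l]+O(|\zeta-z|^2)$.

Let $x\ge0$ and translate all words by $p$. Then $\langle\mathsf y_0,\mathsf y_x\rangle$ is the trace of a product of two such commutators. One acts on the two lines $\bar z$ in the first ordering below, and the other on the two lines $z$ in the last:
\[
(z,\bar z,\bar z,e^x,z)\ \to\ (\bar z,z,\bar z,e^x,z)\ \to\ (\bar z,e^x,z,\bar z,z)\ \to\ (\bar z,e^x,z,z,\bar z).
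\]
The middle step does not involve the leftmost or the rightmost line. Trace these two out by \eqref{Suth}, using $[\fh_{23},S^3_2]=-[\fh_{23},S_3^3]$ on the left. Each commutator becomes the operator $\fb=[\fh(2i\al),S_1^3]$ on the pair $(z,\bar z)$. Tracing out the $x$ lines crossed by this pair gives
\begin{equation}\label{cx}
\langle\mathsf y_0,\mathsf y_x\rangle=\tau\big[\hat\fb\;\sT^x\hat\fb\big],\qquad\hat\fb=B^{1/2}\fb B^{-1/2},\qquad\sT X=\tau_\sigma\big[\sL X\sL^{-1}\big].
\end{equation}

The operator $\fb$ is Hermitian. At $x=0$, formula \eqref{WE} yields
\[
\|\mathsf y_0\|^2=\tau[\fb^2]=\frac23\sum_{j=1}^{D-1}\frac{j^3(1-j^2/D^2)}{(j^2-4\al^2)^2}\le C(\ln D+w^{-2}).
\]
Consecutive eigenvalues of $B$ have ratio between $w$ and $1/w$, so $\tau[\hat\fb^\dagger\hat\fb]\le\tau[\fb^2]/w$. Since $\hat\fb$ is a component of a vector operator, Proposition \ref{gap} and \eqref{cx} give
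\[
|\langle\mathsf y_0,\mathsf y_x\rangle|\le2w^{-1}\|\mathsf y_0\|^2e^{-c|x|/\xi}.
\]
The claim follows from \eqref{logtrick}.
\end{proof}

\section{The linear integral equations and the upper bound}\label{S3}

\subsection{Derivation of the equations}

Fix $\Lambda\ge2$, a test function supported in $[0,\Lambda]$, and a spin word $h$ with at most $\Lambda$ letters. Define the bounded smooth functions
\[
f_D(\la)=K\big(h+2[D,\la]\big)-K(h),\qquad\la\in\R,
\]
so that $f_1=0$. Let $\mathsf s(\la)=1/(2\cosh\pi\la)$, and let $*$ denote convolution on $\R$.

\begin{prop}\label{eqs}
For $2\le D\le\Lambda$,
\begin{equation}\label{lin}
f_D=\big(1-D^{-2}\big)\,\mathsf s*(f_{D+1}+f_{D-1})+\eta_D,\qquad|\eta_D(\la)|+|\eta_D'(\la)|\le C\,\xi\ln^2\Lambda .
\end{equation}
\end{prop}

\begin{proof}
Consider $F(\la,\al)=K(h+p)-K(h)$ on the strip $|\al|\le1/2$. It is even in $\al$, and $F(\la,0)=f_D(\la)$.

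\medskip\noindent$\bullet$ \emph{The boundary values.} By \eqref{K} and Lemma \ref{fusion},
\[
F(\la,\tfrac12)=\big(1-D^{-2}\big)\Big\{\tfrac12f_{D+1}(\la)+\tfrac12f_{D-1}(\la)+\delta_D(\la)\Big\}.
\]
Here $\delta_D=K(g)-\frac12K(g+d)-\frac12K(g-d)$, with $g=h+[D+1,\la]+[D-1,\la]$ and $d=[D+1,\la]-[D-1,\la]$. Equivalently,
\[
\delta_D=\tfrac12\big\langle(U_d-1)A,\,U_g(U_d-1)A\big\rangle .
\]
So $|\delta_D|\le C\xi\ln^2D$ by \eqref{S12}.

\medskip\noindent$\bullet$ \emph{The Laplacian.} By holomorphy, $(\partial_\la^2+\partial_\al^2)F=4\,\partial_{z_1}\partial_{z_2}K(h+[D,z_1]+[D,z_2])$ at $(z_1,z_2)=(z,\bar z)$. On the other hand,
\[
\langle A'_z,U_{h+p}A'_z\rangle=\partial_{z_1}\partial_{\zeta}K\big(h+[D,z_1]+[D,\bar z]+([D,\bar z]-[D,\zeta])\big)\Big|_{z_1=z,\ \zeta=\bar z}.
\]
A function of the word $[D,z_2]-[D,\zeta]$ is constant on the diagonal $z_2=\zeta$. There, $\partial_\zeta$ acts as $-\partial_{z_2}$. Therefore
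\[
(\partial_\la^2+\partial_\al^2)F=-4\,\langle A'_z,U_{h+p}A'_z\rangle .
\]
The word $h+p$ is real, so $U_{h+p}$ is unitary and Proposition \ref{energy} bounds the right side. Lemma \ref{fusion} and $\sum|\phi(x)\phi(y)|\le\Lambda+1$ provide a second bound. Together they give
\begin{equation}\label{Lap}
\big|(\partial_\la^2+\partial_\al^2)F\big|\le C\min\Big\{\xi\,(\ln\Lambda+w^{-2})\ln(2/w),\ \Lambda^5w^{-3/2}\Big\}.
\end{equation}

\medskip\noindent$\bullet$ \emph{Green's formula.} For a bounded even function on the strip,
\[
F(\cdot,0)=2\,\mathsf s*F(\cdot,\tfrac12)-\int_{-1/2}^{1/2}G(\cdot,\al)*(\partial_\la^2+\partial_\al^2)F(\cdot,\al)\,\dd\al,
\]
where
\[
G(\la,\al)=\frac1{4\pi}\ln\frac{\cosh\pi\la+\cos\pi\al}{\cosh\pi\la-\cos\pi\al}.
\]
This is the equation in \eqref{lin}, with $\eta_D$ collecting the terms in $\delta_D$ and $G$. One has $|G|+|\partial_\la G|\le Cw\,e^{-\pi|\la|}(1+|\la+i\al|^{-1})$. Use the first bound of \eqref{Lap} for $w\ge\Lambda^{-10}$ and the second for $w<\Lambda^{-10}$. The two regions contribute at most $C\xi\ln^2\Lambda$ and $C$, respectively.
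\end{proof}

\subsection{Solution with a cut-off on the string length}

Let $m_1$ be the Dirac mass at $0$. For $D\ge2$, put
\[
m_D(\la)=\frac{D^2-1}{4\pi\big(\la^2+(D-1)^2/4\big)\big(\la^2+(D+1)^2/4\big)} .
\]
In Takahashi's solution at infinite temperature \cite{Ta}, this is the density of holes for strings of length $D-1$. We only need the identity
\begin{equation}\label{dual}
\big(1-D^{-2}\big)\,\mathsf s*(m_{D+1}+m_{D-1})=m_D,\qquad D\ge2 .
\end{equation}
It is checked on Fourier transforms. With $q=e^{-|k|/2}$, these are
\[
\hat{\mathsf s}=\frac1{q+q^{-1}},\qquad\hat m_D=\frac{(D+1)q^{D-1}-(D-1)q^{D+1}}{2D}.
\]
The explicit formula for $m_D$ also gives
\begin{equation}\label{mbound}
|m_D'|\le CD^2\xi^{-5/2}\quad(D\ge2),\qquad|m'_{D+1}-m'_{D-1}|\le CD\,\xi^{-5/2}\quad(D\ge3).
\end{equation}

\begin{prop}\label{diff}
For every integer $M$ with $2\le M\le\Lambda/2$,
\[
\Big|\partial_vK\big(h+e+[2,v]\big)\big|_{v=0}\Big|\le C\Big(\frac{\|A(h)-A\|}M+M\ln^2\Lambda\Big).
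\]
\end{prop}

\begin{proof}
The left side is $|f_2'(0)|/2$. Put $W_D=m_D*f_{D+1}-m_{D+1}*f_D$, so that $W_1=f_2$. Convolve \eqref{lin} with $m_{D+1}+m_{D-1}$ and use \eqref{dual}. This gives
\[
W_{D-1}-W_D=(m_{D+1}+m_{D-1})*\eta_D .
\]
By \eqref{lin} and \eqref{mbound}, the derivative of the right side at $0$ is at most $C\ln^2\Lambda\int D^2\xi^{-3/2}\dd\la\le C\ln^2\Lambda$. For the term $m_1*\eta_2$, one uses the bound on $\eta_2'$. Hence $|f_2'(0)-W_D'(0)|\le CM\ln^2\Lambda$ for all $D<2M$.

We now average over $M\le D<2M$. Summation by parts gives
\begin{equation}\label{avg}
\sum_{D=M}^{2M-1}W_D=m_{2M-1}*f_{2M}-m_{M+1}*f_M+\sum_{M<D<2M}(m_{D-1}-m_{D+1})*f_D .
\end{equation}
With $b=A(2[D,\la])-A$, one has
\[
f_D(\la)=\langle A(-h),b\rangle=\langle A(-h)-A,b\rangle-\tfrac12\|b\|^2 .
\]
Writing $\sigma=\|A(h)-A\|$, we get from \eqref{S12} that $|f_D|\le C(\sigma D\xi^{1/2}+D^2\xi)$. By \eqref{mbound}, the derivative at $0$ of \eqref{avg}, divided by $M$, is at most
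\[
C\int_\R\frac{M\big(\sigma M(\la^2+M^2)^{1/2}+M^2(\la^2+M^2)\big)}{(\la^2+M^2)^{5/2}}\,\dd\la\le C\Big(\frac\sigma M+M\Big).\qedhere
\]
\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{upper}
For all $k$ and all $t\ge2$, one has $\Sigma(k,t)\le C(t\ln t)^{4/3}$.
\end{theorem}

\begin{proof}
Set
\[
\Lambda=10t^4,\qquad N=\lceil8t^2\rceil,\qquad u=t/N,\qquad M=1+\big\lceil t^{1/3}(\ln t)^{-2/3}\big\rceil .
\]
Take a test function supported in $[0,\Lambda]$. For $0\le n\le N$, put $g_n=n([2,u]-e)$ and $\sigma_n=\|A(g_n)-A\|$. Then
\[
\sigma_{n+1}^2-\sigma_n^2=-2\big\{K(g_n+[2,u]-e)-K(g_n)\big\}.
\]

Expand the right side to second order in the rapidity of the last letter. Proposition \ref{diff}, with $h=g_n-2e$, bounds the first derivative at $0$ by $C(\sigma_n/M+M\ln^2t)$. For the second derivative, put $b(v)=A([2,v]-e)-A$ and write
\[
K(g_n+[2,v]-e)-K(g_n)=\langle A(-g_n)-A,b(v)\rangle-\tfrac12\|b(v)\|^2 .
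\]
By Lemma \ref{single}, the second derivative is at most $C(\sigma_n+1)$ for $0\le v\le u$. Since $u\le1/M$,
\[
\sigma_{n+1}^2-\sigma_n^2\le Cu\big(\sigma_n/M+M\ln^2t\big).
\]
Summing over $n$ and solving for $\max_n\sigma_n$, we obtain
\[
\max_n\sigma_n\le C\big(t/M+\sqrt{tM}\,\ln t\big)\le C(t\ln t)^{2/3}.
\]

In $L^2(\nu)$, the vector $A(g_N)$ is the $N$-th power of the unimodular function $U_{g_1}$. By Lemmas \ref{dyn} and \ref{single},
\[
\|U_{g_1}^N-e^{it\omega}\|\le N\,\|U_{g_1}-e^{iu\omega}\|\le CNu^2\le C .
\]
Hence $q_\phi(t)\le C(t\ln t)^{4/3}$.

Finally, the Lieb--Robinson bound \cite{LR} gives $|\Gamma_t(x)|\le Ct^2e^{-c(|x|-Ct)_+}$, so that $\sum|x|\,|\Gamma_t(x)|\le Ct^4$. Apply \eqref{select} with $f=\Gamma_t$ and $L=\lceil t^4\rceil$.
\end{proof}

\section{The lower bound and applications}\label{S4}

\subsection{A sum rule}

\begin{prop}\label{sumrule}
For all integers $D\ge2$, all $|k|\le D^{-2}$ and all $t\ge2$,
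\begin{equation}\label{sr}
cD\le\frac{D^2}t\,\Sigma(k,t)^{1/2}+1+\sum_{m\ge0,\ 2^m\le t}2^{-m}\,\Sigma(k,2^m).
\end{equation}
\end{prop}

\begin{proof}
Let $\sb=(D,D/2)$, so that $r=r_\sb=1-2/D^2$. For a test function $\phi$, consider
\[
\mathcal P_\phi=\Big\langle\partial_vA([2,v])\big|_{v=0},\ A([\sb])-A\Big\rangle .
\]

We first compute $\mathcal P_\phi$ from \eqref{two}. Since $r_{(2,v)}=O(v^2)$,
\[
\mathcal P_\phi=\kappa'\sum_{x\ge y}\phi(x)\phi(y)\,r^{x-y},\qquad\kappa'=\partial_v\kappa_{(2,v),\sb}\big|_{v=0}=\frac{D^2-1}{3D^3}\ge\frac1{4D}.
\]
Sum over the two test functions of \eqref{select} and let $L\to\infty$. The sum tends to
\begin{equation}\label{Plow}
\kappa'\,\Re\frac1{1-re^{ik}}\ge\frac{\kappa'(1-r)}{(1-r)^2+k^2}\ge\frac D{10}.
\end{equation}

We next bound $\mathcal P_\phi$ from above. In $L^2(\nu)$, its two entries are the functions $i\omega U_e$ and $U_{[\sb]}-1$. The second is bounded by $2$, and has norm at most $CD^2$ by \eqref{S12}. Splitting the integral at $|\omega|=1/t$ gives
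\[
|\mathcal P_\phi|\le CD^2\Big(\int_{|\omega|\le1/t}\omega^2\,\dd\nu\Big)^{1/2}+2\int_{|\omega|>1/t}|\omega|\,\dd\nu .
\]
The first integral is at most $Ct^{-2}q_\phi(t)$. In the second, the region $|\omega|>1$ contributes at most $C$, by Lemma \ref{dyn}. The region $2^{-m-1}<|\omega|\le2^{-m}$ contributes at most $C2^{-m}q_\phi(2^m)$, because $|e^{i2^m\omega}-1|\ge c$ there.

Sum again over the two test functions and let $L\to\infty$. The non-negative quantities $q_\phi$ add up to $\Sigma(k,\cdot)$ in the limit. Comparison with \eqref{Plow} gives \eqref{sr}.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{lower}
For all $t\ge2$ and $|k|\le c\,t^{-2/3}(\ln t)^{-8/3}$, one has $\Sigma(k,t)\ge c\,t^{4/3}(\ln t)^{-8/3}$. Moreover, $\limsup_{t\to\infty}t^{-4/3}\Sigma(0,t)>0$.
\end{theorem}

\begin{proof}
By Theorem \ref{upper}, and since $\Sigma(k,1)\le C$, the last two terms of \eqref{sr} are at most $Ct^{1/3}(\ln t)^{4/3}$. Take $D=\lceil C_1t^{1/3}(\ln t)^{4/3}\rceil$, with $C_1$ so large that these terms are at most half of the left side. Then $\Sigma(k,t)\ge c\,t^2/D^2$ for $|k|\le D^{-2}$. This is the first claim.

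Suppose that $\Sigma(0,t)=o(t^{4/3})$, and take $k=0$, $D=\lceil t^{1/3}\rceil$. The right side of \eqref{sr} is then $o(D)$, which is impossible.
\end{proof}

\subsection{The magnetisation carried across a bond}

The statements of the main theorem about $\sum x^2\mathcal C(x,t)$ are the case $k=0$ of Theorems \ref{upper} and \ref{lower}. For the remaining one, write
\[
\tau\big[\mathcal J_0(t)^2\big]=\Gamma_t(0)=\int_{-\pi}^\pi\Sigma(k,t)\,\frac{\dd k}{2\pi}.
\]
The Fourier transform of $\mathcal C(\cdot,t)$ is bounded by $1/4$, so \eqref{Sigma} gives $\Sigma(k,t)\le C/k^2$. With Theorem \ref{upper}, the integral is at most $C(t\ln t)^{2/3}$. Since $\Sigma\ge0$, Theorem \ref{lower} shows that it is at least $c\,t^{2/3}(\ln t)^{-16/3}$. The main theorem is proved.

\section*{Conclusion}

At infinite temperature, spin in the Heisenberg chain spreads over distances $t^{2/3}$, up to logarithmic factors. In particular, the spin Drude weight vanishes, and the Green--Kubo quantity $\Sigma(0,t)/t$ diverges as $t^{1/3+o(1)}$. The integral equations of the strings entered the proof as a consequence of the Yang--Baxter equation, with a controlled remainder.

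The result determines the exponent only. We have not removed the logarithms, which are not expected to be present, and we do not identify the scaling function. Finite temperatures are not covered either, since the construction of Section \ref{S1} uses the invariance of the trace under braidings.

\appendix
\section{An auxiliary result}\label{A}

Equip the vector operators on $V_D\otimes V_D$ with the inner product $\langle X,X'\rangle=\sum_b\tau[X^{b\dagger}X'^b]$. The map $\sT$ of \eqref{cx} acts on them componentwise. For a family of operators carrying a vector index, the norm is the square root of the sum of the squared norms.

\begin{prop}\label{gap}
For all $D\ge2$, $\la\in\R$, $|\al|\le1/2$, $m\ge0$ and every vector operator $X$, one has $\|\sT^mX\|\le2e^{-cm/\xi}\|X\|$.
\end{prop}

\begin{proof}
If the numerical radius of an operator is at most $\rho$, its $m$-th power has norm at most $2\rho^m$ \cite{Pe}. It therefore suffices to show that $|\langle X,\sT X\rangle|\le1-c/\xi$ when $\|X\|=1$. Suppose this fails. Then there is a sequence of parameters and of unit vectors $X$ along which $\zeta=\langle X,\sT X\rangle$ satisfies $1-|\zeta|=o(1/\xi)$. We pass to subsequences freely.

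\medskip\noindent$\bullet$ \emph{$\xi$ stays bounded.}
In the limit, equality holds in the Cauchy--Schwarz inequality. So $\sL X^b\sL^{-1}=\zeta X^b$ for all $b$, with $|\zeta|=1$. The products $X^{a\dagger}X^b$ and $X^aX^{b\dagger}$ then commute with $\sL$ and $\sL^\dagger$. By \eqref{L}, they commute with $\bQ$.

These products are also components of rank-two tensors. Hence $X^{a\dagger}X^b=\delta_{ab}E$ and $X^aX^{b\dagger}=\delta_{ab}E'$ for some operators $E,E'$. The first relation makes the ranges of the three $X^a$ orthogonal, and the second makes them equal. Thus $X=0$, a contradiction.

\medskip\noindent$\bullet$ \emph{$\xi\to\infty$: preliminary identities.}
Expanding $\sL^\dagger\sL=1$ in Pauli matrices gives
\begin{equation}\label{alg}
\ell^2+\la^2+\bY^2+\tfrac14\bQ^2=|\mathfrak n|^2,\qquad[Y^1,Y^2]=i\big(2\la Y^3-(\ell+\tfrac14)Q^3\big).
\end{equation}
With a sum over $a$ understood,
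\[
|\mathfrak n|^2\,\sT X=\ell X\ell+\la^2X+Y^aXY^a+\tfrac14Q^aXQ^a\;-\;i\la[\ell,X]+\tfrac i2\big(Q^aXY^a-Y^aXQ^a\big).
\]
The first four terms form the self-adjoint part of this map. Since $X$ changes $j$ by at most one, $\|[\ell,X]\|\le D$. Since $\bQ\cdot\bY=\bY\cdot\bQ=\la\bQ^2$,
\[
Q^aXY^a-Y^aXQ^a=\la[X,\bQ^2]+[Q^a,X]Y^a+Y^a[Q^a,X],
\]
which has norm at most $C\xi$. Hence $|\Im\zeta|\le C/\xi$, and so $1-\varepsilon\Re\zeta=o(1/\xi)$ for some sign $\varepsilon$. By \eqref{alg}, this reads
\begin{equation}\label{small}
\|\ell X-\varepsilon X\ell\|^2+(1-\varepsilon)^2\la^2+\|\bY X-\varepsilon X\bY\|^2+\tfrac14\|\bQ X-\varepsilon X\bQ\|^2=o(\xi).
\end{equation}

\medskip\noindent$\bullet$ \emph{$\xi\to\infty$ and $\varepsilon=-1$.}
From \eqref{small} we get $\la^2=o(\xi)$, so $D\to\infty$. We also get $\|\bQ X\|^2=o(D^2)$ and $\|\ell X\|=O(D)$. But then \eqref{Zdef} gives $\langle X,\ell X\rangle=D^2/4+o(D^2)$, a contradiction.

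\medskip\noindent$\bullet$ \emph{$\xi\to\infty$ and $\varepsilon=1$.}
Now $\|[\ell,X]\|$ and $\|[\bY,X]\|$ are $o(\sqrt\xi)$. By \eqref{alg},
\[
[Y^1,[Y^2,X^1]]-[Y^2,[Y^1,X^1]]=(\ell+\tfrac14)X^2+2i\la[Y^3,X^1]-i[\ell,X^1]Q^3 ,
\]
and the right side equals $\ell X^2$ up to $o(\xi)$ in norm. Pair this identity with $\xi^{-1}\ell X^2$, and move the outer commutators onto that operator. Since $[\bY,\ell]$ has operator norm $O(D^3)$, one has $\|[\bY,\xi^{-1}\ell X]\|=O(\sqrt\xi)$. The left side therefore contributes $o(\xi)$. By rotation invariance, we conclude that $\|\ell X\|=o(\xi)$.

Put $y=2\bQ^2/D^2-1$, whose spectrum lies in $[-1,1]$. Then $\ell=\la^2-D^2y/4+O(1)$. The previous bound forces $\xi\asymp D^2$. It also forces the law of $y$ in the state $\langle X,\cdot\,X\rangle$ to converge to a Dirac mass at some point $y_0\in[0,1]$.

Let $f$ be a polynomial, and let $f_j$ be the value of $f(y)$ on spin $j$. The commutator $[\bY,f(y)]=[\bZ,f(y)]$ has operator norm $O(D)$. Moving one commutator onto $\sum_bX^bX^{b\dagger}$ shows that
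\[
\big\langle X,[Y^a,[Y^a,f(y)]]\,X\big\rangle=O(D)\,\|[\bY,X]\|=o(D^2).
\]
On the other hand, put $q_j=j(D^2-j^2)(j^2-4\al^2)/4$. By \eqref{WE} and \eqref{Zdef}, the double commutator acts on spin $j$ as
\[
-\frac{2}{2j+1}\Big\{q_{j+1}(f_{j+1}-f_j)-q_j(f_j-f_{j-1})\Big\}=-\frac{D^2}2\Big\{\big((1+y)^2(1-y)f'(y)\big)'+o(1)\Big\},
\]
uniformly in $j$. So $\big((1+y)^2(1-y)f'\big)'$ vanishes at $y_0$ for every polynomial $f$. The choice $f=(y-y_0)^2$ gives $y_0=1$. The choice $f=y$ then gives $-4=0$, a contradiction.
\end{proof}

\end{document}
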